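\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{openproblem}{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diver}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title[Fixed-volume inequality for higher Steklov eigenvalues]{A sharp fixed-volume inequality for higher Steklov eigenvalues in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
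Let $m_\ell$ be the index at which the value $\ell$ first appears in the Steklov spectrum of the unit ball of $\R^N$, so that $m_1=1$ and $m_2=N+1$. We prove that, for each $\ell\ge2$ and all sufficiently large $N$, every bounded Lipschitz open set $\Omega\subset\R^N$ satisfies
$$
\sigma_{m_\ell}(\Omega)\le \ell\left(\frac{\omega_N}{|\Omega|}\right)^{1/N},
$$
where $\omega_N$ is the volume of the unit ball. Equality holds only for balls, and the inequality has a remainder quadratic in the Fraenkel asymmetry. This extends Brock's inequality from the first eigenvalue to the bottom of each higher eigenvalue cluster. In high dimensions it determines exactly which of the eigenvalues up to a given cluster are maximized by the ball.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^N$ be a bounded Lipschitz open set, not necessarily connected, with outer unit normal $\nu$. The Steklov problem
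\[
\begin{cases}
\Delta u=0 & \text{in }\Omega,\\
\partial_\nu u=\sigma u & \text{on }\partial\Omega
\end{cases}
\]
has discrete spectrum $0=\sigma_0(\Omega)\le\sigma_1(\Omega)\le\cdots$, listed with multiplicity. Dilating $\Omega$ by $t$ divides each eigenvalue by $t$, so $|\Omega|^{1/N}\sigma_k(\Omega)$ depends only on the shape of $\Omega$. We write $B$ for the unit ball centered at the origin, $\omega_N=|B|$, and
\[
\cA(\Omega)=\min\left\{\frac{|\Omega\,\triangle\,B'|}{|\Omega|}:\ B'\text{ a ball},\ |B'|=|\Omega|\right\}
\]
for the Fraenkel asymmetry.

The eigenspaces of $B$ are the spaces $\cH_j$ of homogeneous harmonic polynomials of degree $j$, with eigenvalue $j$. Put $d_j=\dim\cH_j$ and $m_\ell=d_0+\cdots+d_{\ell-1}$. Then
\begin{equation}\label{eq:ball}
\sigma_k(B)=\ell\qquad\text{for }m_\ell\le k<m_{\ell+1}.
\end{equation}
For example, $m_1=1$, $m_2=N+1$ and $m_3=N(N+3)/2$.

When the boundary measure enters the normalization, several sharp bounds for higher eigenvalues are known. In the plane they are known for every $k$, both for simply connected domains \cite{Weinstock,HPS,GP10} and for domains of arbitrary topology \cite{GKL}. For $N\ge7$, Vinokurov found the sharp bounds for $\sigma_1$ and $\sigma_2$ under a normalization involving both area and volume \cite{Vinokurov}. We refer to \cite{CGGS,GP17} for surveys.

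At fixed volume, the sharp results in the literature concern the first cluster $\sigma_1,\dots,\sigma_N$. Brock proved that the ball minimizes $\sum_{j=1}^N1/\sigma_j$, and hence maximizes $\sigma_1$ \cite{Brock}. Brasco, De Philippis, and Ruffini added a remainder proportional to $\cA(\Omega)^2$ \cite{BDR}. The ball also maximizes $\sigma_1\cdots\sigma_N$. This is due to Henrot, Philippin, and Safoui for convex domains \cite{HePhSa} and to Zhang, Tang, and Li in general \cite{ZTL}, answering a question in \cite{Henrot}. All these proofs use the coordinate functions as trial functions, and so they give no information beyond $\sigma_N$.

For individual higher eigenvalues, Bogosel, Bucur, and Giacomini proved the existence of maximizers in a relaxed class \cite{BBG}. Candidates have been computed in the plane \cite{AKO} and in dimensions three and four \cite{Antunes}. The planar candidates are not disks for any $k\ge2$. Perturbation theory shows that the ball is stationary at the indices $m_\ell$ \cite{VO,TV}. To our knowledge, however, no maximizer of $\sigma_k$ at fixed volume has been identified for any $k\ge2$, in any dimension $N\ge 2$.

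\begin{openproblem}
For which $k$ and $N$ does the ball maximize $\sigma_k$ among sets of prescribed volume?
\end{openproblem}

Our main result shows that in high dimensions the answer is very different from the one suggested by the planar computations.

\begin{theorem}\label{thm:main}
For every $\ell\ge2$ there are $N_\ell$ and $c_\ell>0$ with the following property. If $N\ge N_\ell$ and $\Omega\subset\R^N$ is a bounded Lipschitz open set, then
\begin{equation}\label{eq:main}
\left(\frac{|\Omega|}{\omega_N}\right)^{1/N}\sigma_{m_\ell}(\Omega)\le \ell-\frac{c_\ell}{N}\,\cA(\Omega)^2.
\end{equation}
In particular, balls are the only maximizers of $\sigma_{m_\ell}$ at fixed volume.
\end{theorem}

The constant $\ell$ is optimal by \eqref{eq:ball}. The first case of the theorem is $\sigma_{N+1}(\Omega)\le2(\omega_N/|\Omega|)^{1/N}$, which concerns the first eigenvalue not covered by \cite{Brock,ZTL}. No other indices can be added.

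\begin{corollary}\label{cor:indices}
Let $\ell\ge2$, $N\ge\max(N_2,\dots,N_\ell)$, and $1\le k<m_{\ell+1}$. The ball maximizes $\sigma_k$ among bounded Lipschitz open sets of given volume if and only if $k\in\{m_1,\dots,m_\ell\}$.
\end{corollary}

At the other indices of polynomial size, away from the ends of the clusters, the ball is still asymptotically optimal.

\begin{theorem}\label{thm:asymptotic}
Let $\ell\ge2$ and $0<\gamma\le1/2$. If $m_\ell\le k_N\le N^{\ell-\gamma}$ for all large $N$, then
\[
\lim_{N\to\infty}\ \sup\bigl\{\sigma_{k_N}(\Omega):\Omega\subset\R^N,\ |\Omega|=\omega_N\bigr\}=\ell .
\]
\end{theorem}

The difficulty in Theorem~\ref{thm:main} is that a trial function must be orthogonal to $m_\ell$ unknown eigenfunctions, whereas translations supply only $N$ parameters. We count dimensions instead. If $\Omega$ has deficit $D$ relative to the ball, the trace of the relevant quadratic form on $\cH_\ell$ gains an amount of order $N^\ell D$. The main new ingredient, Proposition~\ref{prop:moment}, is an estimate for the moment tensors of $\Omega$. It shows that the interaction with lower degrees costs at most $N^{\ell-1/2}D$, up to logarithms. This estimate needs a Poincar\'e inequality, which a general set does not have. The second ingredient, Proposition~\ref{prop:localization}, recovers one by splitting $\Omega$ along nodal sets.

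Several tools are borrowed. The passage from the boundary to the interior by the divergence theorem follows \cite{BDR,FL}. Lemma~\ref{lem:transport} is a version for the ball of Talagrand's inequality \cite{Talagrand}, proved in the manner of \cite{Cordero}. Moment bounds are derived from a Poincar\'e inequality as in \cite{GM}, and the competitor in Corollary~\ref{cor:indices} is of the kind used in \cite{WK}.

The threshold $N_\ell$ is effective, but it is large and we have not computed it. The computations in \cite{AKO} indicate that some restriction on the dimension is necessary. We do not know whether the conclusion holds for $N=3$, or whether $N_\ell$ can be chosen independently of $\ell$.

Section~\ref{sec:prelim} sets up the trial functions. Section~\ref{sec:moment} contains the moment estimate, and Section~\ref{sec:count} turns it into a count of eigenvalues. The localization is carried out in Section~\ref{sec:local}, and the main results are proved in Section~\ref{sec:proof}.

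\section{Preliminaries}\label{sec:prelim}

We fix $\ell\ge2$ and $0<\gamma\le1/2$, and take $N$ large in terms of these two numbers. The letters $c,C$ denote positive constants depending only on $\ell$ and $\gamma$, and $\Lambda$ denotes a quantity of the form $C(\log N)^C$. All three may change from line to line. Every $o(1)$ is bounded by a function of $N,\ell,\gamma$ that tends to zero as $N\to\infty$. In particular, it is uniform in $\Omega$.

By scaling we assume $|\Omega|=\omega_N$. Put $dV=dx/\omega_N$, and for $u\in H^1(\Omega)$ set
\[
\|u\|^2=\int_\Omega u^2\,dV,\qquad
\cE(u)=\frac1N\int_\Omega|\nabla u|^2\,dV,\qquad
\cB(u)=\frac1{N\omega_N}\int_{\partial\Omega}u^2\,dS .
\]
Then $\sigma_k(\Omega)$ is the minimum, over $(k+1)$-dimensional subspaces of $H^1(\Omega)$, of the maximum of $\cE/\cB$. Both theorems are proved by contradiction from a hypothesis of the form
\begin{equation}\tag{H}\label{H}
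\sigma_n(\Omega)>\tau,\qquad n\le N^{\ell-\gamma},\qquad \ell-\frac1N\le\tau\le\ell+1 .
\end{equation}
Call a subspace of $H^1(\Omega)$ \emph{admissible} if $\cE\le\tau\cB$ on it. Under \eqref{H}, every admissible subspace has dimension at most $n$. If $W,W'$ are admissible and $uu'=0$ a.e.\ for all $u\in W$ and $u'\in W'$, then the sum $W\oplus W'$ is direct and admissible.

We begin with a criterion that does not involve the boundary.

\begin{lemma}\label{lem:neumann}
There is a constant $C_0=C_0(\ell)$ such that every subspace on which $\cE(u)\le(\tau-C_0N^{-1/2})\|u\|^2$ is admissible. In particular, so is every subspace on which $\cE(u)\le\|u\|^2$.
\end{lemma}

\begin{proof}
Apply the sharp Sobolev inequality in $BV(\R^N)$ to $u^2$, extended by zero (see, for instance, \cite{MV}). Together with H\"older's inequality and $|\Omega|=\omega_N$, it gives
\[
N\int_\Omega u^2\,dx\le N\omega_N^{1/N}\|u^2\|_{L^{N/(N-1)}}\le\int_{\partial\Omega}u^2\,dS+2\int_\Omega|u||\nabla u|\,dx .
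\]
Hence $\|u\|^2\le\cB(u)+N^{-1/2}(\|u\|^2+\cE(u))$, and we may take $C_0=(\ell+1)(\ell+2)$.
\end{proof}

Our trial functions are harmonic polynomials multiplied by a weight. Let $\psi\in H^1(\Omega)$ be nonnegative with $\|\psi\|=1$, and extend it by zero. We write $x$ for a random vector with law $\psi^2dV$, and put $r=|x|$ and $\lambda=\cE(\psi)$. Set
\[
\delta=(\log N)^{-2}.
\]
We call $\psi$ a \emph{weight} if, for every locally Lipschitz function $f$ on $\R^N$,
\begin{align}
\cE(\psi f)&=\lambda\,\E f(x)^2+\frac1N\E|\nabla f(x)|^2,\label{eq:W1}\\
\Var f(x)&\le\frac{100}{\delta N}\,\E|\nabla f(x)|^2.\label{eq:W2}
\end{align}
Whenever we work with a weight, we translate $\Omega$ so that $\E x=0$. A weight is \emph{diffuse} if
\[
\lambda\le(\log N)^{-1/2}\qquad\text{and}\qquad\mathbb P\bigl(\psi(x)>N^{6\ell}\bigr)\le(\log N)^{-1/2}.
\]
For $0\le\eta\le1/N$, a weight is \emph{$\eta$-flat} if $\lambda\le\eta^4$ and $\|\psi-1\|\le\eta^2$. Such a weight is diffuse, because $\mathbb P(\psi(x)>2)\le4\|\psi-1\|^2$. It also satisfies
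\begin{equation}\label{eq:excess}
\int(\psi^2-1)_+\,dV\le\|\psi-1\|\,\|\psi+1\|\le2\eta^2 .
\end{equation}

Throughout, $y$ denotes a random vector uniformly distributed in $B$. The first nonzero Neumann eigenvalue of $B$ exceeds $N$ \cite{LS}, so
\begin{equation}\label{eq:ballP}
\Var f(y)\le\frac1N\E|\nabla f(y)|^2 .
\end{equation}

\begin{lemma}\label{lem:tails}
Let $\psi$ be a weight.
\begin{enumerate}
\item For $1\le k\le4\ell$ and $\theta\in\R^N$, we have $\E|x\cdot\theta|^k\le\Lambda N^{-k/2}|\theta|^k$, and the same bound holds for $y$. Moreover, $\E r^{4\ell}\le\Lambda$.
\item If $\E r^2\le2$, then $\E(r-2)_+^{2j}\le\E(r-2)_+^2$ for $1\le j\le2\ell$. In particular, $\E r^{4\ell}\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $|\theta|=1$ and $b_j=\E|x\cdot\theta|^{2j}$. By \eqref{eq:W2}, $b_1\le\Lambda/N$. For $j\ge2$, applying \eqref{eq:W2} to $|x\cdot\theta|^j$ and using H\"older's inequality gives $b_j\le b_{j-1}^{j/(j-1)}+\Lambda N^{-1}b_{j-1}$. By induction $b_j\le\Lambda N^{-j}$ for $j\le2\ell$, which proves the first bound. For $y$, use \eqref{eq:ballP} instead. The bound on $\E r^{4\ell}$ follows from $r^{4\ell}\le N^{2\ell-1}\sum_ix_i^{4\ell}$.

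If $\E r^2\le2$, then $f=(r-2)_+^j$ vanishes with probability at least $1/2$, so $\E f^2\le2\Var f$. For $2\le j\le2\ell$, \eqref{eq:W2} therefore gives
\[
\E(r-2)_+^{2j}\le\frac{200j^2}{\delta N}\E(r-2)_+^{2j-2}\le\E(r-2)_+^{2j-2}.\qedhere
\]
\end{proof}

Finally, we recall some standard facts about harmonic polynomials. Let $\|p\|_0$ be the $L^2$ norm for the uniform probability measure on the unit sphere. The spaces $\cH_j$ are mutually orthogonal for this norm, and all traces and Hilbert--Schmidt norms of quadratic forms refer to it. For $j\le\ell$,
\[
d_j=(1+o(1))\frac{N^j}{j!},\qquad m_\ell=(1+o(1))\,d_{\ell-1}.
\]
If $(p_\alpha)$ is an orthonormal basis of $\cH_j$, then
\begin{equation}\label{eq:addition}
\sum_\alpha p_\alpha^2=d_jr^{2j},\qquad \sum_\alpha|\nabla p_\alpha|^2=d_j\,j(N+2j-2)\,r^{2j-2}.
\end{equation}
We can write $p_\alpha(x)=\langle A_\alpha,x^{\otimes j}\rangle$, where the $A_\alpha$ are mutually orthogonal symmetric traceless tensors with
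\begin{equation}\label{eq:tensor}
|A_\alpha|^2=\frac{N(N+2)\cdots(N+2j-2)}{j!}\le CN^j .
\end{equation}
Here $|\cdot|$ is the Euclidean norm on tensors. We often use the identity $|\E T|^2=\E\langle T,T'\rangle$, where $T$ is a random tensor and a prime denotes an independent copy.

\section{A moment estimate}\label{sec:moment}

In this section we compare the moment tensors of a weight with those of the ball. The comparison uses the following coupling.

\begin{lemma}\label{lem:transport}
Let $\rho\,dV$ be a compactly supported probability measure on $\R^N$. There is a coupling of $y$ with a random vector $z$ of law $\rho\,dV$ such that
\[
\E|z-y|^2\le\E|z|^2-\frac N{N+2}+3\left(\E\bigl(1-\rho(z)^{-1/N}\bigr)_+^2\right)^{1/2}.
\]
\end{lemma}

\begin{proof}
By the theorems of Brenier and McCann \cite[Theorems~2.12 and~4.8]{Villani}, there is a convex function $\varphi$ on $B$ such that $z=\nabla\varphi(y)$ has law $\rho\,dV$ and $\rho(\nabla\varphi)\det\nabla^2\varphi=1$ a.e., where $\nabla^2\varphi$ is the Alexandrov Hessian. The distributional Laplacian of $\varphi$ dominates $\tr\nabla^2\varphi$, which is at least $N\rho(\nabla\varphi)^{-1/N}$ by the arithmetic-geometric mean inequality. Since $\nabla\varphi$ is bounded, we may test this inequality with $1-|y|^2$. We obtain
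\[
2\,\E\,y\cdot z\ge N\,\E\bigl[(1-|y|^2)\rho(z)^{-1/N}\bigr].
\]
A direct computation gives $N\E(1-|y|^2)=2\E|y|^2=2N/(N+2)$ and $N^2\E(1-|y|^2)^2\le8$. Expanding $\E|z-y|^2$ and applying the Cauchy--Schwarz inequality proves the claim.
\end{proof}

For a weight $\psi$, put $\rho=\psi^2$ and define its \emph{deficit} by
\begin{align*}
D={}&\int_{\{r>1\}}(r^2-1)\rho\,dV+\int_{\{1/2<r<1\}}(1-r^2)(1-\rho)_+\,dV\\
&+\frac1N\int_{\{r<1/2\}}(1-\rho)_+\,dV .
\end{align*}

\begin{lemma}\label{lem:asymmetry}
For every weight, $\cA(\Omega)^2\le16ND$.
\end{lemma}

\begin{proof}
Let $\alpha=\int_B(1-\rho)_+\,dV\in[0,1]$. Since $\rho=0$ outside $\Omega$, we have $\cA(\Omega)\le2\alpha$. The shell $\{1-\alpha/(2N)<r<1\}$ has $V$-measure at most $\alpha/2$. On the rest of $B$, the coefficient of $(1-\rho)_+$ in the definition of $D$ is at least $\alpha/(2N)$. Hence $D\ge\alpha^2/(4N)$.
\end{proof}

We now prove the moment estimate. What matters is that its right-hand side is linear in $D$, however small $D$ is.

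\begin{proposition}\label{prop:moment}
Let $\psi$ be an $\eta$-flat weight with $\E r^2\le2$, and let $h\in C^1[0,\infty)$ satisfy $|h|+|h'|\le C$. Then, for $0\le k\le2\ell$,
\begin{equation}\label{eq:moment}
\bigl|\E\,h(|x|)\,x^{\otimes k}-\E\,h(|y|)\,y^{\otimes k}\bigr|^2\le\Lambda N^{-k/2}(D+\eta).
\end{equation}
\end{proposition}

\begin{proof}
We first fill in the central half-ball. Put
\[
\beta=\int_{\{r<1/2\}}(1-\rho)_+\,dV,\qquad
\tilde\rho=\frac{\max(\rho,\mathbf 1_{\{r<1/2\}})}{1+\beta},
\]
and let $z$ have law $\tilde\rho\,dV$. Since $\beta\le\min(2^{-N},ND)$, we have $\beta^2\le N^{-\ell}D$. By Lemma~\ref{lem:tails}(2), replacing $x$ by $z$ changes the tensor in \eqref{eq:moment} by at most $C\beta$ in norm. It therefore suffices to prove \eqref{eq:moment} for $z$. Note that $|\E z|\le\beta$ and that $z$ also satisfies Lemma~\ref{lem:tails}(1).

Couple $z$ and $y$ as in Lemma~\ref{lem:transport}, and set $\xi=z-y$. We have
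\[
\E|z|^2-\frac N{N+2}=\int(r^2-1)(\tilde\rho-\mathbf 1_B)\,dV\le D+\frac{2\beta}{N+2}\le3D .
\]
Moreover, by \eqref{eq:excess},
\[
\E\bigl(1-\tilde\rho(z)^{-1/N}\bigr)_+^2\le\E\bigl(1-\tilde\rho(z)^{-1}\bigr)_+=\int(\tilde\rho-1)_+\,dV\le2\eta^2 .
\]
Thus $\E|\xi|^2\le C(D+\eta)$. Lemma~\ref{lem:tails}(2) gives $\E(r-2)_+^{2\ell+2}\le\E(r-2)_+^2\le D$. Treating the events $|z|\le3$ and $|z|>3$ separately, we find
\begin{equation}\label{eq:weightedW2}
\E|\xi|^2(1+|z|)^{2\ell}\le C(D+\eta).
\end{equation}

Expand $z^{\otimes k}=(y+\xi)^{\otimes k}$. Up to permutations of the factors, the tensor $h(|z|)z^{\otimes k}-h(|y|)y^{\otimes k}$ is a sum of at most $2^k$ terms of the following types:
\begin{align*}
T_1&=\bigl(h(|z|)-h(|y|)\bigr)z^{\otimes k},\\
T_2&=h(|y|)\,\xi\otimes\xi\otimes\zeta_3\otimes\cdots\otimes\zeta_k,\qquad \zeta_i\in\{y,\xi\},\\
T_3&=\xi\otimes Y,\qquad Y=h(|y|)\,y^{\otimes(k-1)}.
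\end{align*}
For the first type, we use symmetry and then apply Lemma~\ref{lem:tails}(1) in the primed variables:
\[
|\E T_1|^2\le C\,\E|\xi||\xi'||z\cdot z'|^k\le C\,\E|\xi|^2|z\cdot z'|^k\le\Lambda N^{-k/2}\,\E|\xi|^2|z|^k .
\]
Both $y$ and $\xi=z-y$ satisfy Lemma~\ref{lem:tails}(1). H\"older's inequality in the primed variables therefore gives
\[
|\E T_2|^2\le C\,\E(\xi\cdot\xi')^2\prod_{i=3}^k|\zeta_i\cdot\zeta_i'|\le\Lambda N^{-k/2}\,\E|\xi|^2(1+|z|)^{k-2}.
\]
By \eqref{eq:weightedW2}, both bounds have the required form.

It remains to estimate $T_3$. For a tensor $A$ of order $j\le2\ell$,
\[
\E\langle A,y^{\otimes j}\rangle^2=\langle A\otimes A,\E y^{\otimes2j}\rangle\le|A|^2\bigl(\E(y\cdot y')^{2j}\bigr)^{1/2}\le\Lambda N^{-j/2}|A|^2 .
\]
Let $A$ be a symmetric tensor of order $k-1$ with $|A|=1$. Apply \eqref{eq:ballP} to $\langle A,Y\rangle$, and use the last bound for $A$ and for its slices, whose squared norms sum to one. This gives
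\[
\Var\langle A,Y\rangle\le\frac\Lambda N\bigl(N^{-(k-1)/2}+N^{-(k-2)/2}\bigr)\le\Lambda N^{-k/2}.
\]
By duality, $|\E\,\xi_a(Y-\E Y)|^2\le\Lambda N^{-k/2}\E\xi_a^2$ for each coordinate $\xi_a$ of $\xi$. We sum over $a$ and use $|\E\xi|\le\beta$ to obtain
\[
|\E T_3|^2\le\Lambda N^{-k/2}\E|\xi|^2+C\beta^2\le\Lambda N^{-k/2}(D+\eta).
\]
This proves \eqref{eq:moment}.
\end{proof}

\section{A counting estimate}\label{sec:count}

We now count the admissible directions among the functions $\psi f$, with $f$ a harmonic polynomial. The map $f\mapsto\psi f$ is injective, since $\psi>0$ on a set of positive measure. The first estimate is a rough one that applies to every diffuse weight.

\begin{lemma}\label{lem:rough}
Assume \eqref{H}, and let $\psi$ be a diffuse weight. Then $\tau=\ell+o(1)$ and $\E r^2=1+o(1)$. Moreover, $\psi\cH_{\ell-1}$ contains an admissible subspace of dimension $(1-o(1))m_\ell$.
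\end{lemma}

\begin{proof}
Since $\psi$ is diffuse, $(1-\psi(x)^{-2/N})_+\le12\ell(\log N)/N$ outside an event of probability $o(1)$. Lemma~\ref{lem:transport} thus gives a coupling with
\begin{equation}\label{eq:roughW2}
0\le\E|x-y|^2\le\E r^2-1+o(1).
\end{equation}
Put $\tau'=\tau-\lambda-C_0N^{-1/2}=\tau-o(1)$ and
\[
q_0(f)=\frac1N\E|\nabla f(x)|^2-\tau'\,\E f(x)^2 .
\]
By \eqref{eq:W1} and Lemma~\ref{lem:neumann}, $\psi F$ is admissible whenever $q_0\le0$ on the space $F$. Hence $q_0$ has at most $n$ nonpositive eigenvalues on $\cH_\ell$.

Let $G$ be the form $\E f(x)^2$ on $\cH_\ell$. Its entries are $\langle A_\alpha\otimes A_\beta,\E x^{\otimes2\ell}\rangle$. By \eqref{eq:tensor}, Bessel's inequality, and Lemma~\ref{lem:tails}(1),
\[
\|G\|_{\HS}^2\le CN^{2\ell}\,\E(x\cdot x')^{2\ell}\le\Lambda N^\ell .
\]
Since $q_0\ge-\tau G$, the trace of $q_0$ on $\cH_\ell$ is at least $-\tau\sqrt n\,\|G\|_{\HS}\ge-\Lambda N^{\ell-\gamma/2}$. By \eqref{eq:addition}, this means that
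\[
\tau'\,\E r^{2\ell}\le(\ell+o(1))\,\E r^{2\ell-2}+o(1).
\]
Now $\E r^{2\ell}\ge\E r^2\,\E r^{2\ell-2}$ by Chebyshev's association inequality, and $\E r^{2\ell-2}\ge(\E r^2)^{\ell-1}\ge1-o(1)$ by \eqref{eq:roughW2}. Hence $\tau'\E r^2\le\ell+o(1)$. In view of \eqref{H} and \eqref{eq:roughW2}, we conclude that
\[
\tau=\ell+o(1),\qquad\E r^2=1+o(1),\qquad\E|x-y|^2=o(1).
\]

For the last assertion, put $j=\ell-1$ and consider on $\cH_j$ the nonnegative form
\[
a(f)=\E|f(x)-f(y)|^2+\frac1N\E|\nabla f(x)-\nabla f(y)|^2 .
\]
By \eqref{eq:tensor} and Bessel's inequality,
\begin{align*}
\tr a&\le CN^j\,\E\bigl(|x^{\otimes j}-y^{\otimes j}|^2+|x^{\otimes(j-1)}-y^{\otimes(j-1)}|^2\bigr)\\
&\le CN^j\,\E|x-y|^2(1+r)^{2j-2}.
\end{align*}
Since $|x-y|\le1+r$, the Cauchy--Schwarz inequality and Lemma~\ref{lem:tails}(2) give $\tr a=o(1)d_j$. So, for a fixed $t>0$, we have $a(f)\le t^2\|f\|_0^2$ on a subspace of dimension $(1-o(1))d_j$. On the ball,
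\[
\frac1N\E|\nabla f(y)|^2=j\|f\|_0^2,\qquad\E f(y)^2=\frac N{N+2j}\|f\|_0^2 .
\]
On this subspace, therefore,
\[
q_0(f)\le\bigl[(\sqrt{\ell-1}+t)^2-\ell(1-t)^2+o(1)\bigr]\|f\|_0^2 .
\]
The bracket is negative if $t=t(\ell)$ is small and $N$ is large.
\end{proof}

For the exact count we need a lemma from linear algebra.

\begin{lemma}\label{lem:matrix}
Let $H_0\oplus H_1$ be an orthogonal sum of Euclidean spaces. Let $Z$ be a symmetric form with blocks $Z_{00},Z_{01},Z_{11}$, and let $e$ be a nonnegative form with diagonal blocks $e_0,e_1$. Suppose that $Q$ is a quadratic form with
\[
Q(a+b)\le-|a|^2+Z(a+b)+e(a+b),\qquad a\in H_0,\ b\in H_1,
\]
and that $Q$ is nonpositive on no subspace of dimension greater than $\dim H_0$. Then $Q\le0$ on a subspace of $H_0$ of codimension
\[
s\le16\|Z_{00}\|_{\HS}^2+8\tr e_0,
\]
and
\[
-\tr Z_{11}\le2\tr e_1+2\|Z_{01}\|_{\HS}^2+\sqrt s\,\|Z_{11}\|_{\HS}.
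\]
\end{lemma}

\begin{proof}
The form $Z_{00}$ has at most $16\|Z_{00}\|_{\HS}^2$ eigenvalues above $1/4$, and $e_0$ has at most $8\tr e_0$ eigenvalues above $1/8$. So $Z_{00}+2e_0\le1/2$ on a subspace $F\subset H_0$ whose codimension $s$ satisfies the stated bound. Since $e(a+b)\le2e(a)+2e(b)$, for $a\in F$ we have
\[
Q(a+b)\le-\tfrac12|a|^2+2\langle a,Z_{01}b\rangle+Z_{11}(b)+2e_1(b)\le T(b),
\]
where $T(b)=Z_{11}(b)+2e_1(b)+2|Z_{01}b|^2$. Let $P$ be the spectral projection of $T$ for $(-\infty,0]$. Then $Q\le0$ on $F\oplus PH_1$, so $P$ has rank at most $s$. As $T\ge Z_{11}$, we obtain
\[
\tr T\ge\tr(PT)\ge\tr(PZ_{11})\ge-\sqrt s\,\|Z_{11}\|_{\HS}.\qedhere
\]
\end{proof}

We can now prove the main counting estimate. Write $\cH_{<\ell}=\cH_0\oplus\cdots\oplus\cH_{\ell-1}$.

\begin{proposition}\label{prop:count}
Assume \eqref{H} with $n=m_\ell$ and $\tau=\ell-\varepsilon$, where $0\le\varepsilon\le1/N$. Let $\psi$ be an $\eta$-flat weight. Then
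\begin{equation}\label{eq:Dbound}
D\le C(\varepsilon+\eta),
\end{equation}
and $\psi\cH_{<\ell}$ contains an admissible subspace of codimension at most $\Lambda N^{\ell-1}(\varepsilon+\eta)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:rough}, $\E r^2\le2$, so Lemma~\ref{lem:tails}(2) and Proposition~\ref{prop:moment} apply.

The vector field $X=2x/(1+r^2)$ satisfies $|X|\le1$. The divergence theorem gives
\[
\cB(\psi f)\ge\frac1N\int_\Omega\diver(\psi^2f^2X)\,dV
\ge\frac1N\E\diver(f^2X)-\frac2N\int_\Omega\psi|\nabla\psi|f^2\,dV .
\]
Together with \eqref{eq:W1}, this yields
\[
Q(f):=\frac\ell\tau\bigl(\cE(\psi f)-\tau\cB(\psi f)\bigr)\le q(f)+e(f),
\]
where
\begin{align*}
q(f)&=\frac1N\E\bigl[|\nabla f|^2-\ell\diver(f^2X)\bigr],\\
e(f)&=\frac\varepsilon N\E|\nabla f|^2+2\lambda\,\E f^2+\frac{2\ell}N\int_\Omega\psi|\nabla\psi|f^2\,dV .
\end{align*}
We regard these as forms on $\cH_{<\ell}\oplus\cH_\ell$. Let $q_B$ be the form obtained from $q$ by replacing $x$ with $y$, and put $Z=q-q_B$. Since $X=\nu$ on $\partial B$, the form $q_B$ is diagonal and equals $j-\ell$ on $\cH_j$. Thus Lemma~\ref{lem:matrix} applies with $H_0=\cH_{<\ell}$ and $H_1=\cH_\ell$, by \eqref{H}. We estimate the quantities that appear in it.

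We start with $e$. By \eqref{eq:addition}, Lemma~\ref{lem:tails}(2), and the Cauchy--Schwarz inequality, its trace on $\cH_j$ is at most $Cd_j(\varepsilon+\lambda+\sqrt{\lambda/N})$. Hence
\begin{equation}\label{eq:e}
\tr e_0\le CN^{\ell-1}(\varepsilon+\eta),\qquad\tr e_1\le CN^\ell(\varepsilon+\eta).
\end{equation}

Next we bound $Z$. Let $p=\langle A,x^{\otimes i}\rangle\in\cH_i$ and $\tilde p=\langle\tilde A,x^{\otimes j}\rangle\in\cH_j$, and put $k=i+j$. Then
\[
\frac1N\diver(p\tilde pX)=h_k(r)\,p\tilde p,\qquad
h_k(r)=\frac{2(N+k)}{N(1+r^2)}-\frac{4r^2}{N(1+r^2)^2},
\]
and $|h_k|+|h_k'|\le C$. If $ij\ne0$, we also have
\[
\nabla p\cdot\nabla\tilde p=ij\,\bigl\langle A\otimes\tilde A,\ x^{\otimes(i-1)}\otimes I\otimes x^{\otimes(j-1)}\bigr\rangle,
\]
where $I$ is the identity matrix and $|I|^2=N$. If $ij=0$, this term vanishes. Therefore $Z(p,\tilde p)=\langle A\otimes\tilde A,T\rangle$ for a tensor $T$ that depends only on $i$ and $j$. By Proposition~\ref{prop:moment},
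\[
|T|^2\le\Lambda\bigl(N^{-1}N^{-(k-2)/2}+N^{-k/2}\bigr)(D+\eta)\le\Lambda N^{-k/2}(D+\eta).
\]
By \eqref{eq:tensor} and Bessel's inequality, the restriction of $Z$ to $\cH_i\times\cH_j$ has squared Hilbert--Schmidt norm at most $\Lambda N^{(i+j)/2}(D+\eta)$. Summing over the blocks gives
\begin{equation}\label{eq:Z}
\begin{gathered}
\|Z_{00}\|_{\HS}^2\le\Lambda N^{\ell-1}(D+\eta),\qquad
\|Z_{01}\|_{\HS}^2\le\Lambda N^{\ell-1/2}(D+\eta),\\
\|Z_{11}\|_{\HS}^2\le\Lambda N^{\ell}(D+\eta).
\end{gathered}
\end{equation}

It remains to bound the trace of $Z_{11}$. By \eqref{eq:addition}, the trace of $q$ on $\cH_\ell$ is $-d_\ell\,\E g(r^2)$, where
\[
g(t)=\frac\ell N\left[(N+2\ell-2)\,t^{\ell-1}\,\frac{t-1}{t+1}+\frac{4t^\ell}{(1+t)^2}\right].
\]
Since $\ell\ge2$, the last term in the bracket is increasing, and it equals $1$ at $t=1$. Consequently,
\begin{align*}
g(t)-g(1)&\ge\tfrac\ell2(t-1)&&\text{for }t\ge1,\\
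g(1)-g(t)&\ge\tfrac\ell2\,4^{1-\ell}(1-t)&&\text{for }\tfrac14\le t\le1,\\
g(1)-g(t)&\ge\tfrac{3\ell}{4N}&&\text{for }0\le t\le\tfrac14 .
\end{align*}
Moreover, $|g|\le C$ on $[0,1]$. Both $\rho$ and $\mathbf 1_B$ are probability densities, so \eqref{eq:excess} gives
\begin{equation}\label{eq:trace}
-\tr Z_{11}=d_\ell\int\bigl(g(r^2)-g(1)\bigr)(\rho-\mathbf 1_B)\,dV\ge d_\ell\,(cD-C\eta^2).
\end{equation}

Lemma~\ref{lem:matrix}, together with \eqref{eq:e} and \eqref{eq:Z}, gives $s\le\Lambda N^{\ell-1}(D+\varepsilon+\eta)$. Inserting \eqref{eq:trace} into its last inequality and dividing by $d_\ell\ge cN^\ell$, we find
\[
cD\le C(\varepsilon+\eta)+\Lambda N^{-1/2}(D+\varepsilon+\eta).
\]
For large $N$ the term containing $D$ on the right can be absorbed. This proves \eqref{eq:Dbound}, and the bound on the codimension $s$ follows.
\end{proof}

\section{A localization argument}\label{sec:local}

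In this section we assume \eqref{H} and construct weights. Let $\phi_i$ be the orthonormal eigenfunctions of $\cE$ relative to $\|\cdot\|^2$ on $H^1(\Omega)$ whose eigenvalues are at most $1$. These are Neumann eigenfunctions. By Lemma~\ref{lem:neumann}, there are at most $n\le N^\ell$ of them. Let $\Pi$ be the orthogonal projection onto their span, and put
\[
K=\Bigl(\sum_i\phi_i^2\Bigr)^{1/2},\qquad M=N^{5\ell}.
\]
Then $K\in H^1(\Omega)$, $\|K\|^2\le N^\ell$, and $\cE(K)\le N^\ell$. For $u\in H^1(\Omega)$,
\begin{equation}\label{eq:Pi}
|\Pi u|\le K\|u\|\quad\text{a.e.},\qquad\|u-\Pi u\|^2\le\cE(u).
\end{equation}

For a measurable set $U\subset\Omega$, let $H(U)$ be the space of functions in $H^1(\Omega)$ that vanish a.e.\ outside $U$. It is closed, and it is stable under taking positive parts and multiplying by Lipschitz functions. If it is nonzero, let $\lambda_1(U)\le\lambda_2(U)$ be the two lowest eigenvalues of $\cE$ relative to $\|\cdot\|^2$ on $H(U)$, and let $\psi_U\ge0$ be a normalized first eigenfunction.

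\begin{lemma}\label{lem:split}
Suppose $H(U)\ne0$. If $\lambda_2(U)\ge\lambda_1(U)+\delta$, then $\psi_U$ is a weight. Otherwise, $U$ contains two disjoint measurable sets $U^\pm$ with $\lambda_1(U^\pm)\le\lambda_1(U)+\delta$.
\end{lemma}

\begin{proof}
Testing the equation of $\psi_U$ with $\psi_Uf^2$ gives \eqref{eq:W1}. If $\E f(x)=0$, then $\psi_Uf$ is orthogonal to $\psi_U$, so
\[
\bigl(\lambda_2(U)-\lambda_1(U)\bigr)\E f(x)^2\le\frac1N\E|\nabla f(x)|^2 .
\]
This proves the first assertion.

For the second, let $\phi$ be a second eigenfunction orthogonal to $\psi_U$. If $\phi$ changes sign, its positive and negative parts both have Rayleigh quotient $\lambda_2(U)$, and we take $U^\pm=\{\pm\phi>0\}$. If it does not, then $\phi\psi_U=0$ a.e., and we take $\{\phi\ne0\}$ and $\{\psi_U>0\}$, modified on a null set.
\end{proof}

On the set where $K$ is not too large, this splitting cannot be repeated many times.

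\begin{lemma}\label{lem:terminate}
If $U\subset\{K<2M\}$ and $\lambda_1(U)\le2\delta$, then $H(U)$ contains a diffuse weight.
\end{lemma}

\begin{proof}
If $U'\subset U$ and $\lambda_1(U')\le1/4$, then \eqref{eq:Pi} gives
\[
1=\|\psi_{U'}\|\le2M\,V(U')^{1/2}+\tfrac12,\qquad\text{so}\qquad V(U')\ge(4M)^{-2}.
\]
Start from $U_0=U$. As long as the second alternative of Lemma~\ref{lem:split} holds for $U_j$, let $U_{j+1}$ be the one of the sets $U_j^\pm$ with smaller measure. Then
\[
V(U_j)\le2^{-j},\qquad\lambda_1(U_j)\le(j+2)\delta .
\]
Let $J$ be the least integer with $2^{-J}<(4M)^{-2}$. Since $J\le C\log N$, we have $(J+2)\delta\le1/4$, and the lower bound on the volume shows that step $J$ cannot be reached. The procedure therefore stops at a weight $\psi=\psi_{U_j}$ with $\lambda\le C\delta\log N=C/\log N$.

On the set $\{\psi>4M\}$ we have $|\Pi\psi|\le2M\le\psi/2$. Hence \eqref{eq:Pi} gives
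\[
\mathbb P(\psi(x)>4M)\le4\|\psi-\Pi\psi\|^2\le4\lambda,
\]
and $\psi$ is diffuse.
\end{proof}

We arrive at the following trichotomy. Informally, $\Omega$ is well connected, or it has two substantial pieces, or it has one main piece and a tiny appendage.

\begin{proposition}\label{prop:localization}
Under \eqref{H}, at least one of the following holds.
\begin{enumerate}
\item The constant function $1$ is a weight, and hence a $0$-flat weight.
\item There are two diffuse weights whose product vanishes a.e.
\item There are an $\eta$-flat weight $\psi$, with $\eta=\Lambda N^{-\ell}$, and a nonzero $w\in H^1(\Omega)$ such that $\psi w=0$ a.e.\ and $\cE(w)\le\|w\|^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
The function $1$ always satisfies \eqref{eq:W1}. If (1) fails, there is therefore a $v\in H^1(\Omega)$ with
\[
\int_\Omega v\,dV=0,\qquad\|v\|=1,\qquad\cE(v)<\frac\delta{100}.
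\]
Put $L=N^{2\ell}$ and $w=(|v|-2L)_+$. Let $\zeta(t)=\min\{1,(2-t)_+\}$ and $\chi=\zeta(K/M)$. The bounds on $K$ give
\[
\cE(\chi)\le N^{-9\ell},\qquad\|1-\chi\|^2\le V(\{K>M\})\le N^{-9\ell}.
\]

Suppose first that $\|w\|<1/2$, and let $U=\{K<2M\}$. Let $v_0$ be the truncation of $v$ at $\pm2L$, so that $|v-v_0|=w$. For $a^2+b^2=1$, the function $u=\chi(a+bv_0)$ belongs to $H(U)$, and $|a+bv_0|\le3L$. Hence
\begin{align*}
\|u\|&\ge\|a+bv\|-\|w\|-3L\|1-\chi\|\ge\tfrac25,\\
\cE(u)^{1/2}&\le\cE(v)^{1/2}+3L\,\cE(\chi)^{1/2}\le\tfrac15\sqrt\delta .
\end{align*}
Thus $\lambda_2(U)\le\delta/4$. By Lemma~\ref{lem:split}, $U$ contains disjoint sets $U^\pm$ with $\lambda_1(U^\pm)\le2\delta$. Applying Lemma~\ref{lem:terminate} to each of them gives (2).

Suppose now that $\|w\|\ge1/2$. Then $\cE(w)\le\cE(v)\le\|w\|^2$. Let
\[
U=\{K<2M\}\cap\{|v|<2L\},\qquad\chi_0=\chi\,\zeta(|v|/L)\in H(U).
\]
We have $\cE(\chi_0)^{1/2}\le2N^{-2\ell}$ and $\|1-\chi_0\|\le2N^{-2\ell}$, so $\lambda_1(U)\le CN^{-4\ell}$. If $\lambda_2(U)<\lambda_1(U)+\delta$, we obtain (2) as before.

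Otherwise $\psi=\psi_U$ is a weight, and $\psi w=0$ a.e. Write $\chi_0=a\psi+u$ with $u$ orthogonal to $\psi$. Then $a\ge0$ and $\delta\|u\|^2\le\cE(u)\le\cE(\chi_0)$, whence $\|1-a\psi\|\le\Lambda N^{-2\ell}$. Since $\|1\|=\|\psi\|=1$, the same bound holds for $|1-a|$. So $\|\psi-1\|\le\Lambda N^{-2\ell}$, and (3) holds.
\end{proof}

\section{Proof of the Steklov inequality}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Normalize $|\Omega|=\omega_N$ and take $\gamma=1/2$, so that $m_\ell\le N^{\ell-\gamma}$ for large $N$. Let $C_1$ be the constant in \eqref{eq:Dbound}, and set
\[
c_\ell=\min\left\{\frac14,\frac1{32C_1}\right\},\qquad\varepsilon=\frac{c_\ell}N\,\cA(\Omega)^2 .
\]
If $\cA(\Omega)=0$, then the Lipschitz set $\Omega$ is a ball, and \eqref{eq:main} is an equality by \eqref{eq:ball}. Otherwise $0<\varepsilon\le1/N$. Suppose that \eqref{eq:main} fails. Then \eqref{H} holds with $n=m_\ell$ and $\tau=\ell-\varepsilon$. We rule out each alternative of Proposition~\ref{prop:localization}.

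In case (2), Lemma~\ref{lem:rough} gives two admissible subspaces with disjoint supports, each of dimension $(1-o(1))m_\ell$. Their sum is admissible and has dimension greater than $m_\ell$, which contradicts \eqref{H}.

In cases (1) and (3) we have an $\eta$-flat weight $\psi$. By Lemma~\ref{lem:asymmetry} and \eqref{eq:Dbound},
\[
\varepsilon\le16c_\ell D\le\tfrac12(\varepsilon+\eta),
\]
so $\varepsilon\le\eta$. In case (1) we have $\eta=0$, which contradicts $\varepsilon>0$.

In case (3) we have $\eta=\Lambda N^{-\ell}$, so the codimension in Proposition~\ref{prop:count} is at most $\Lambda/N<1$. Thus the whole space $\psi\cH_{<\ell}$, of dimension $m_\ell$, is admissible. The line $\R w$ is admissible by Lemma~\ref{lem:neumann}, and $\psi w=0$ a.e. Hence $\psi\cH_{<\ell}\oplus\R w$ is an admissible subspace of dimension $m_\ell+1$. This again contradicts \eqref{H}, and \eqref{eq:main} is proved.
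\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:indices}]
The ball is a maximizer for $k=m_1$ by Brock's inequality, and for $k=m_2,\dots,m_\ell$ by Theorem~\ref{thm:main}.

Now let $m_j<k<m_{j+1}$ with $j\ge1$. Let $\Omega$ be the union of two balls with disjoint closures and radii $t=1/(j+1)$ and $(1-t^N)^{1/N}$, so that $|\Omega|=\omega_N$. The second ball has radius less than one, so at most $m_j$ of its eigenvalues lie in $[0,j]$. The first ball has exactly one eigenvalue in $[0,j]$. Since $k\ge m_j+1$, it follows that $\sigma_k(\Omega)>j=\sigma_k(B)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymptotic}]
By \eqref{eq:ball}, the supremum is at least $\ell$. Fix $0<t\le1$, and suppose that $|\Omega|=\omega_N$ and $\sigma_{k_N}(\Omega)>\ell+t$. Then \eqref{H} holds with $n=k_N$ and $\tau=\ell+t$. Each alternative of Proposition~\ref{prop:localization} provides a diffuse weight, so Lemma~\ref{lem:rough} gives $t=o(1)$. This is impossible once $N$ is large in terms of $\ell$, $\gamma$, and $t$.
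\end{proof}

\begin{thebibliography}{99}

\bibitem{AKO}
E.~Akhmetgaliyev, C.-Y. Kao, and B.~Osting,
\emph{Computational methods for extremal Steklov problems},
SIAM J. Control Optim. \textbf{55} (2017), 1226--1240.

\bibitem{Antunes}
P.~R.~S. Antunes,
\emph{Numerical calculation of extremal Steklov eigenvalues in 3D and 4D},
Comput. Math. Appl. \textbf{104} (2021), 50--58.

\bibitem{BBG}
B.~Bogosel, D.~Bucur, and A.~Giacomini,
\emph{Optimal shapes maximizing the Steklov eigenvalues},
SIAM J. Math. Anal. \textbf{49} (2017), 1645--1680.

\bibitem{BDR}
L.~Brasco, G.~De Philippis, and B.~Ruffini,
\emph{Spectral optimization for the Stekloff--Laplacian: the stability issue},
J. Funct. Anal. \textbf{262} (2012), 4675--4710.

\bibitem{Brock}
F.~Brock,
\emph{An isoperimetric inequality for eigenvalues of the Stekloff problem},
Z. Angew. Math. Mech. \textbf{81} (2001), 69--71.

\bibitem{CGGS}
B.~Colbois, A.~Girouard, C.~Gordon, and D.~Sher,
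\emph{Some recent developments on the Steklov eigenvalue problem},
Rev. Mat. Complut. \textbf{37} (2024), 1--161.

\bibitem{Cordero}
D.~Cordero-Erausquin,
\emph{Some applications of mass transport to Gaussian-type inequalities},
Arch. Ration. Mech. Anal. \textbf{161} (2002), 257--269.

\bibitem{FL}
P.~Freitas and R.~S. Laugesen,
\emph{From Neumann to Steklov and beyond, via Robin: the Weinberger way},
Amer. J. Math. \textbf{143} (2021), 969--994.

\bibitem{GKL}
A.~Girouard, M.~Karpukhin, and J.~Lagac\'e,
\emph{Continuity of eigenvalues and shape optimisation for Laplace and Steklov problems},
Geom. Funct. Anal. \textbf{31} (2021), 513--561.

\bibitem{GP10}
A.~Girouard and I.~Polterovich,
\emph{On the Hersch--Payne--Schiffer inequalities for Steklov eigenvalues},
Funct. Anal. Appl. \textbf{44} (2010), 106--117.

\bibitem{GP17}
A.~Girouard and I.~Polterovich,
\emph{Spectral geometry of the Steklov problem},
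J. Spectral Theory \textbf{7} (2017), 321--359.

\bibitem{GM}
M.~Gromov and V.~D. Milman,
\emph{A topological application of the isoperimetric inequality},
Amer. J. Math. \textbf{105} (1983), 843--854.

\bibitem{Henrot}
A.~Henrot,
\emph{Extremum Problems for Eigenvalues of Elliptic Operators},
Birkh\"auser, Basel, 2006.

\bibitem{HePhSa}
A.~Henrot, G.~A. Philippin, and A.~Safoui,
\emph{Some isoperimetric inequalities with application to the Stekloff problem},
J. Convex Anal. \textbf{15} (2008), 581--592.

\bibitem{HPS}
J.~Hersch, L.~E. Payne, and M.~M. Schiffer,
\emph{Some inequalities for Stekloff eigenvalues},
Arch. Rational Mech. Anal. \textbf{57} (1975), 99--114.

\bibitem{LS}
L.~Lorch and P.~Szego,
\emph{Bounds and monotonicities for the zeros of derivatives of ultraspherical Bessel functions},
SIAM J. Math. Anal. \textbf{25} (1994), 549--554.

\bibitem{MV}
F.~Maggi and C.~Villani,
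\emph{Balls have the worst best Sobolev inequalities},
J. Geom. Anal. \textbf{15} (2005), 83--121.

\bibitem{Talagrand}
M.~Talagrand,
\emph{Transportation cost for Gaussian and other product measures},
Geom. Funct. Anal. \textbf{6} (1996), 587--600.

\bibitem{TV}
C.~H. Tan and R.~Viator,
\emph{Steklov eigenvalues of nearly hyperspherical domains},
Proc. R. Soc. A \textbf{480} (2024).

\bibitem{VO}
R.~Viator and B.~Osting,
\emph{Steklov eigenvalues of nearly spherical domains},
SIAM J. Control Optim. \textbf{60} (2022), 1546--1562.

\bibitem{Villani}
C.~Villani,
\emph{Topics in Optimal Transportation},
Graduate Studies in Mathematics, vol.~58, American Mathematical Society, Providence, RI, 2003.

\bibitem{Vinokurov}
D.~Vinokurov,
\emph{Geometric bounds for Steklov and weighted Neumann eigenvalues on Euclidean domains},
arXiv:2604.03418 (2026).

\bibitem{Weinstock}
R.~Weinstock,
\emph{Inequalities for a classical eigenvalue problem},
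J. Rational Mech. Anal. \textbf{3} (1954), 745--753.

\bibitem{WK}
S.~A. Wolf and J.~B. Keller,
\emph{Range of the first two eigenvalues of the Laplacian},
Proc. Roy. Soc. London Ser. A \textbf{447} (1994), 397--412.

\bibitem{ZTL}
H.~Zhang, Q.~Tang, and Y.~Li,
\emph{A sharp fixed-volume product inequality for the first $N$ nonzero Steklov eigenvalues},
arXiv:2606.22571 (2026).

\end{thebibliography}
\end{document}
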